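\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\db}{\bar\partial}

\begin{document}

\title[Supercritical problems in the plane]{Asymptotic analysis and a priori bounds for supercritical problems in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Dirichlet problem
\[
-\Delta u=\lambda f(u)\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,
\]
in a smooth bounded domain $\Omega\subset\R^2$, when $f$ grows faster than the Trudinger--Moser inequality allows. The model case is $f(u)=ue^{|u|^p}$ with $p>2$. We prove that, in every domain, solutions with bounded Morse index are uniformly bounded. In every simply connected domain we prove that the solution is unique for small $\lambda$, which is a planar counterpart of Pohozaev's nonexistence theorem, and that unbounded sequences of solutions converge to singular solutions. No sign or symmetry condition is imposed, and the threshold $p=2$ is sharp.
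\end{abstract}

\maketitle

\section{Introduction}

Fix a bounded domain $\Omega\subset\R^2$ with smooth boundary and a function $f\in C^1(\R)$, and put $F(t)=\int_0^tf$. This paper deals with classical solutions, of any sign, of
\begin{equation}\label{P}
\begin{cases}-\Delta u=\lambda f(u)&\text{in }\Omega,\\ u=0&\text{on }\partial\Omega,\end{cases}
\end{equation}
where $\lambda>0$ and $f$ is supercritical for the Trudinger--Moser embedding. We answer two questions: whether a bound on the Morse index prevents blow-up, and whether large solutions exist when $\lambda$ is small.

It is useful to recall first the situation in dimension $N\ge3$. For supercritical nonlinearities and star-shaped domains, Pohozaev's identity \cite{Poh} gives nonexistence of nontrivial solutions, or uniqueness for small $\lambda$ \cite{Sch}. Star-shapedness cannot be replaced by contractibility \cite{Pas}. Bounds in terms of the Morse index go back to Bahri and Lions \cite{BL} in the subcritical case. For $3\le N\le9$ they were obtained by Dancer and Farina \cite{DF} for $e^u$, and by Figalli and Zhang \cite{FZ} for general convex supercritical nonlinearities in convex domains.

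In the plane the critical growth is $e^{t^2}$. For $f(t)=te^{t^2}$ positive solutions exist for all small $\lambda$ \cite{Adi}. Positive blowing-up solutions with bounded energy consist of a smooth weak limit and finitely many bubbles \cite{Dru,DT}; see \cite{MTV} for sign changing examples. Energy bounds for positive solutions of the critical problem in simply connected domains were recently obtained in \cite{HWZ}; see also \cite{CLPZ}.

Much less is known above the critical growth. The classical Pohozaev identity does not detect the threshold, because $F(t)/(tf(t))\to0$ on both sides of it. Dancer \cite{Dan} found infinitely many bifurcation points in domains with symmetries. The most complete results concern the disc, where positive solutions are radial. They were proved by Kumagai and by Naimen, after earlier work of Atkinson and Peletier \cite{AP} (see also \cite{dFR}). In a model case they read as follows.

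\begin{theorem}[Kumagai \cite{Kum}, Naimen \cite{Nai}]\label{radial}
Let $\Omega$ be a disc and $f(t)=e^{t^p}$ for $t\ge0$, with $p>2$. For positive solutions of \eqref{P}:
\begin{itemize}
\item[i)] the solution is unique when $\lambda$ is small;
\item[ii)] the Morse index diverges as $\|u\|_\infty\to\infty$, and a singular solution exists;
\item[iii)] blowing-up solutions develop an infinite sequence of bubbles, described by regular and singular Liouville equations.
\end{itemize}
\end{theorem}

We extend i) to all simply connected domains, and the Morse index statement in ii) to all domains, allowing the solutions to change sign. Our supercriticality assumption is
\begin{equation}\tag{H1}\label{H1}
F(t)\to+\infty\ \text{ as }|t|\to\infty,\qquad \liminf_{|t|\to\infty}\frac{tf(t)}{F(t)\log F(t)}>2 .
\end{equation}
For the result on the Morse index we also require regular behavior at infinity:
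\begin{equation}\tag{H2}\label{H2}
f(-t)=-f(t)\ \text{ for large }t,\qquad \lim_{t\to+\infty}\frac{F(t)f'(t)}{f(t)^2}=1 .
\end{equation}
Both conditions hold for $te^{|t|^p}$ with $p>2$. For positive solutions only the behavior at $+\infty$ matters, so $e^{t^p}$ with $p>2$ and $\exp(e^t)$ are covered as well. We use the following notation:
\begin{itemize}
\item $m(u)$ is the Morse index of a solution, that is, the maximal dimension of a subspace of $H^1_0(\Omega)$ on which $\int_\Omega(|\nabla\varphi|^2-\lambda f'(u)\varphi^2)$ is negative definite;
\item $\lambda_1$ is the first Dirichlet eigenvalue of $\Omega$, and $\log_+=\max\{\log,0\}$;
\item $\theta>2$ and $t_0>0$ are constants, given by \eqref{H1}, such that
\begin{equation}\label{super}
F(t)\ge e,\qquad tf(t)\ge\theta F(t)\log F(t)\qquad\text{for }|t|\ge t_0 .
\end{equation}
\end{itemize}

\begin{theorem}\label{morse}
Let $\Omega\subset\R^2$ be any smooth bounded domain and assume \eqref{H1} and \eqref{H2}. For all $M\in\mathbb N$ and $\Lambda>0$ there is $C$ such that every solution of \eqref{P} with $\lambda\le\Lambda$ and $m(u)\le M$ satisfies $\|u\|_\infty\le C$.
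\end{theorem}

\begin{theorem}\label{poho}
Let $\Omega\subset\R^2$ be a smooth, bounded, simply connected domain and assume \eqref{H1}. Then:
\begin{itemize}
\item[i)] there is $\lambda_0>0$ such that \eqref{P} has exactly one solution for each $\lambda<\lambda_0$; in particular, if $f(0)=0$, it has no nontrivial solution;
\item[ii)] for every $\Lambda>0$, the solutions with $\lambda\le\Lambda$ are bounded in $H^1_0(\Omega)$;
\item[iii)] if $(\lambda_k,u_k)$ are solutions with $\lambda_k\le\Lambda$ and $\|u_k\|_\infty\to\infty$, then along a subsequence $\lambda_k\to\lambda_\infty>0$ and $u_k\rightharpoonup u_\infty$ in $H^1_0(\Omega)$, where $f(u_\infty)\in L^1(\Omega)$, $-\Delta u_\infty=\lambda_\infty f(u_\infty)$ in the sense of distributions, and $u_\infty\notin L^\infty(\Omega)$.
\end{itemize}
\end{theorem}

\begin{remark}
The constant $2$ in \eqref{H1} is optimal. For $f(t)=te^{t^2}$ the lower limit equals $2$, and the least energy solutions of \cite{Adi} exist for all $\lambda<\lambda_1$, have Morse index one and blow up as $\lambda\to0$. Simple connectedness cannot be removed from Theorem \ref{poho}: in an annulus, with $f(t)=te^{|t|^p}$, the mountain pass theorem gives a positive radial solution for every $\lambda<\lambda_1$.
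\end{remark}

To our knowledge both theorems are new even for positive solutions in a general convex domain, and for nonradial sign changing solutions in the disc.

Our starting point is the analysis of sign changing Lane--Emden solutions by De Marchis, Ianni and Pacella \cite{DIP}. They exhaust the concentration points by a procedure modelled on \cite{Dru}. They then show that the flux of an inner bubble persists at larger scales, where it acts as a Dirac source and determines the next layer of a bubble tower.

The same mechanism suggests \eqref{H1}. A Liouville bubble of height $\gamma$ has flux $8\pi F(\gamma)/f(\gamma)$, and its radius $r$ satisfies $\log(1/r)\approx\frac12\log F(\gamma)$. Between the scales $r$ and $1$, this flux lowers $u$ by about $2F(\gamma)\log F(\gamma)/f(\gamma)$. Under \eqref{H1} that is only a fraction of $\gamma$. So every layer needs another layer below it, and no finite tower can reach the boundary value.

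The difficulty is to turn this heuristic into a proof without symmetry, when bubbles of both signs may cluster or approach $\partial\Omega$. We split the solution at a high level, instead of at a radius, and treat all that lies above this level as one source. The energy of this source is controlled through its Hopf differential, a classical form of the Pohozaev identity (see \cite{BBH}). The new ingredient is to estimate that differential by Astala's sharp inequality for the Beurling transform \cite{Ast}. Its constant gives exactly the number $2$ in \eqref{H1}.

Section \ref{S2} carries out the exhaustion for solutions with bounded Morse index. Section \ref{S3} shows that the upper part of a solution cannot be detached from the rest. The two theorems are proved in Section \ref{S4}. Section \ref{S5} contains an application to the Gelfand problem and some questions.

\section{Asymptotic analysis in general domains}\label{S2}

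In this section we assume \eqref{H1} and \eqref{H2}, and $(\lambda_k,u_k)$ is a sequence of solutions with
\begin{equation}\label{ind}
\lambda_k\le\Lambda,\qquad m(u_k)\le M .
\end{equation}
We pass to subsequences without relabelling. For $t\ge t_0$ set
\[
\ell(t)=\frac{f(t)}{F(t)},\qquad a(t)=\frac{f(t)^2}{F(t)},
\]
and extend $a$ to $\R$ by $a(t)=a(\max\{|t|,t_0\})$.

\begin{lemma}\label{fprop}
If $t_0$ is large, then $f$ and $a$ are increasing on $[t_0,\infty)$, and:
\begin{itemize}
\item[(i)] $|f|+|f'|\le Ca$ and $f'\ge-C$ on $\R$, and $\log a(t)\ge c|t|^\theta$ for large $|t|$;
\item[(ii)] $|f(t)|\le Cf'(t)\,(\log|f(t)|)^{-1/2}$ for large $|t|$;
\item[(iii)] as $t\to+\infty$ we have $\ell(t)\to\infty$, $f'(t)/a(t)\to1$ and, locally uniformly in $s\in\R$,
\[
\frac{f(t+s/\ell(t))}{f(t)}\to e^s,\qquad \frac{a(t+s/\ell(t))}{a(t)}\to e^s .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Integrating \eqref{super} gives $\log F(t)\ge ct^\theta$ for $t\ge t_0$. Hence
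\[
\ell(t)\ge\frac{\theta\log F(t)}t\ge c\,(\log F(t))^{1/2}.
\]
By \eqref{H2}, as $t\to+\infty$,
\[
f'\sim a=f\ell,\qquad (\log f)'\sim(\log a)'\sim\ell=(\log F)',\qquad (1/\ell)'\to0 .
\]
In particular $\log f\sim\log a\sim\log F$. This proves the monotonicity, (i) and (ii). Since $(1/\ell)'\to0$, we have $\ell(t+s/\ell(t))/\ell(t)\to1$ locally uniformly in $s$. Integrating $(\log f)'$ and $(\log a)'$ from $t$ to $t+s/\ell(t)$ gives (iii).
\end{proof}

Consider $n\ge0$ sequences of points $x_{i,k}\in\Omega$ such that
\[
\gamma_{i,k}:=|u_k(x_{i,k})|\to\infty,\qquad r_{i,k}:=\big(\lambda_ka(\gamma_{i,k})\big)^{-1/2}\to0 .
\]
Let $\sigma_{i,k}$ be the sign of $u_k(x_{i,k})$. Put $R_{n,k}(x)=\min_i|x-x_{i,k}|$, with $R_{0,k}\equiv1$, and
\[
U_{i,k}(y)=\ell(\gamma_{i,k})\big(\sigma_{i,k}u_k(x_{i,k}+r_{i,k}y)-\gamma_{i,k}\big).
\]
In analogy with \cite[Section 2]{DIP} we consider three properties.
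\begin{itemize}
\item[$(\mathcal P^n_1)$] $|x_{i,k}-x_{j,k}|/r_{i,k}\to\infty$ whenever $i\ne j$.
\item[$(\mathcal P^n_2)$] For every $i$, $\operatorname{dist}(x_{i,k},\partial\Omega)/r_{i,k}\to\infty$ and $U_{i,k}\to U_i$ in $C^1_{loc}(\R^2)$, where $-\Delta U_i=e^{U_i}$.
\item[$(\mathcal P^n_3)$] $\lambda_kR_{n,k}^2\,a(u_k)\le C$ in $\Omega$.
\end{itemize}
The next proposition adapts the exhaustion of \cite{DIP}. As in \cite{DIP2}, it is the Morse index that stops the procedure.

\begin{proposition}\label{exh}
Under \eqref{ind} there is $n\le M$ such that, along a subsequence, $(\mathcal P^n_1)$, $(\mathcal P^n_2)$ and $(\mathcal P^n_3)$ hold for suitable points.
\end{proposition}

\begin{proof}
\emph{Step 1. If $(\mathcal P^n_1)$ and $(\mathcal P^n_2)$ hold and $(\mathcal P^n_3)$ fails, one more point can be added.}

Let $x_k$ maximize $\lambda_kR_{n,k}^2a(u_k)$ in $\overline\Omega$. Along a subsequence the maximum tends to $\infty$. Since $\lambda_k$ and $R_{n,k}$ are bounded, $\gamma_k=|u_k(x_k)|\to\infty$. Define $r_k,\sigma_k,U_k$ as above. Then $R_{n,k}(x_k)/r_k\to\infty$, so $r_k\to0$.

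If $|x_k-x_{i,k}|/r_{i,k}$ were bounded for some $i$, then $(\mathcal P_2^n)$ and Lemma \ref{fprop}(iii) would bound the maximum. Hence $(\mathcal P^{n+1}_1)$ holds with $x_{n+1,k}=x_k$.

Fix $L>0$. In $\Omega\cap B_{Lr_k}(x_k)$ we have $R_{n,k}=(1+o(1))R_{n,k}(x_k)$, and so $a(u_k)\le(1+o(1))a(\gamma_k)$. By Lemma \ref{fprop} this gives $|u_k|\le\gamma_k+o(1)/\ell(\gamma_k)$ there. Consequently, on the corresponding rescaled set,
\begin{equation}\label{resc}
U_k\le o(1),\qquad -\Delta U_k=\frac{\sigma_kf(u_k(x_k+r_ky))}{f(\gamma_k)},\qquad|\Delta U_k|\le1+o(1).
\end{equation}

Suppose that $\operatorname{dist}(x_k,\partial\Omega)/r_k$ is bounded along a subsequence, so that the rescaled domains converge to a half-plane. Consider
\[
\frac{\sigma_ku_k(x_k+r_ky)}{\gamma_k}=1+\frac{U_k(y)}{\gamma_k\ell(\gamma_k)} .
\]
On bounded sets these functions have modulus at most $1+o(1)$ and Laplacian $o(1)$. They vanish on the boundary and equal $1$ at the origin. By elliptic estimates up to the boundary they converge to a harmonic function in the half-plane that vanishes on its boundary and attains its maximum $1$. This contradicts the strong maximum principle.

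The rescaled domains therefore invade $\R^2$. From \eqref{resc}, $U_k(0)=0$ and Harnack's inequality, $U_k$ is locally bounded. By elliptic estimates and Lemma \ref{fprop}(iii), a subsequence converges in $C^1_{loc}$ to a solution of $-\Delta U=e^U$. This is $(\mathcal P_2^{n+1})$.

\smallskip
\emph{Step 2. If $(\mathcal P^n_1)$ and $(\mathcal P^n_2)$ hold, then $n\le M$.}

By Lemma \ref{fprop}(iii), $r_{i,k}^2\lambda_kf'(u_k(x_{i,k}+r_{i,k}y))\to e^{U_i(y)}$ locally uniformly. Let $\eta$ equal $1$ in $B_1$, $\log(L/|y|)/\log L$ in $B_L\setminus B_1$, and $0$ elsewhere. For $L$ large,
\[
\int|\nabla\eta|^2=\frac{2\pi}{\log L}<\int e^{U_i}\eta^2\qquad\text{for all }i .
\]
For large $k$ the functions $\eta((x-x_{i,k})/r_{i,k})$ are negative directions for the linearized form at $u_k$, and their supports are disjoint subsets of $\Omega$. Hence $n\le M$.

The proposition follows by iterating Step 1 from $n=0$.
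\end{proof}

Let $\mathcal S\subset\overline\Omega$ be the finite, possibly empty, set of limits of the points $x_{i,k}$. By $(\mathcal P^n_3)$ and Lemma \ref{fprop}(i),
\begin{equation}\label{locbd}
\lambda_kf(u_k)\ \text{ is bounded in }L^\infty_{loc}(\overline\Omega\setminus\mathcal S).
\end{equation}

\begin{proposition}\label{limit}
If in addition $\lambda_k\to\lambda_\infty>0$, then a subsequence of $(u_k)$ converges locally uniformly in $\overline\Omega\setminus\mathcal S$ to a bounded function.
\end{proposition}

\begin{proof}
By $(\mathcal P^n_3)$, both $u_k$ and $\Delta u_k$ are locally bounded in $\overline\Omega\setminus\mathcal S$. So a subsequence converges in $C^1_{loc}(\overline\Omega\setminus\mathcal S)$ to a function $u$ with $-\Delta u=\lambda_\infty f(u)$ in $\Omega\setminus\mathcal S$ and $u=0$ on $\partial\Omega\setminus\mathcal S$. We must bound $u$ near a point of $\mathcal S$, which we take as the origin. Near it, $(\mathcal P^n_3)$ and Lemma \ref{fprop}(i) give
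\begin{equation}\label{growth}
|\Delta u|\le C|x|^{-2},\qquad |u|\le C\big(\log(1/|x|)\big)^{1/\theta}.
\end{equation}
Below, $\delta$ is so small that $\overline B_\delta$ contains no other point of $\mathcal S$.

\smallskip
\emph{Case 1: $0\in\partial\Omega$.} For small $\delta$, the polar angle has a smooth branch $\vartheta$ on $(\overline\Omega\cap\overline B_\delta)\setminus\{0\}$ with $|\vartheta|\le\pi$. For $\varepsilon>0$ let
\[
\psi=A(\pi^2+1-\vartheta^2)+\varepsilon\log(\delta/|x|),\qquad\text{so that}\quad-\Delta\psi=2A|x|^{-2}.
\]
Choose $A$, independent of $\varepsilon$, so that $-\Delta\psi\ge|\Delta u|$, and $\psi\ge|u|$ on $\overline\Omega\cap\partial B_\delta$. By \eqref{growth}, $\psi\ge|u|$ also near the origin. The maximum principle gives $|u|\le\psi$ in $\Omega\cap B_\delta$, and we let $\varepsilon\to0$.

\smallskip
\emph{Case 2: $0\in\Omega$.} For $\delta$ small enough,
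\begin{equation}\label{stab}
\lambda_\infty\int f'(u)\varphi^2\le\int|\nabla\varphi|^2
\end{equation}
for all Lipschitz $\varphi$ with compact support in $B_\delta\setminus\{0\}$. Otherwise there would be $M+1$ functions with disjoint supports violating \eqref{stab}, and then $m(u_k)>M$ for large $k$. A point has zero capacity and $f'\ge-C$. So, by Fatou's lemma, \eqref{stab} holds for all Lipschitz $\varphi$ with compact support in $B_\delta$.

Let $x\in B_{\delta/4}$ and let $\rho$ be small. Take $\varphi=1$ in $B_\rho(x)$, $\varphi=0$ outside $B_{\delta/2}(x)$, and logarithmic in between. Both $\int|\nabla\varphi|^2$ and $\int\varphi^2$ are at most $C/\log(1/\rho)$. Therefore
\[
\int_{B_\rho(x)}\max\{f'(u),0\}\le\frac{C}{\log(1/\rho)} .
\]
Separating the sets $\{|f(u)|\le1/\rho\}$ and $\{|f(u)|>1/\rho\}$, and using Lemma \ref{fprop}(ii) on the second, we get
\[
\int_{B_\rho(x)}|f(u)|\le\pi\rho+C\big(\log(1/\rho)\big)^{-3/2},
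\]
uniformly in $x$. The right-hand side is integrable near $0$ with respect to $d\rho/\rho$. Hence the logarithmic potential $P$ of $\lambda_\infty f(u)\chi_{B_{\delta/4}}$ is bounded in $B_{\delta/4}$. The function $u-P$ is harmonic in $B_{\delta/4}\setminus\{0\}$, and it is $o(\log(1/|x|))$ by \eqref{growth}. Its singularity is removable, so $u$ is bounded near $0$.
\end{proof}

Thus blow-up with bounded Morse index would have to take place on top of a bounded function, or with $\lambda_k\to0$. The next section excludes both possibilities.

\section{Supercritical growth: analysis of the upper part of the solutions}\label{S3}

In this section only \eqref{H1} is assumed. We identify $\R^2$ with $\mathbb C$ and write $\D$ for the unit disc. The Cauchy and Beurling transforms are
\[
\mathcal Ch(z)=\frac1\pi\int\frac{h(\xi)}{z-\xi}\,dA(\xi),\qquad \mathcal Bh=\partial\,\mathcal Ch .
\]
The operator $\mathcal B$ is an isometry of $L^2(\mathbb C)$. For compactly supported $h\in W^{1,2}$ one has $\mathcal C\db h=h$ and $\mathcal C\partial h=\mathcal Bh$; see \cite{AIM}. We use the following consequence of the area distortion theorem, due to Astala \cite{Ast} (see also Eremenko and Hamilton \cite{EH}): \emph{there is an absolute constant $\alpha$ such that}
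\begin{equation}\label{astala}
\int_{\D}|\mathcal B\chi_E|\le|E|\log\frac{\alpha}{|E|}\qquad\text{\emph{for every measurable }}E\subset\D .
\end{equation}
What matters is that the factor in front of the right-hand side is $1$.

\begin{lemma}\label{LlogL}
Let $\kappa>1$ and $I>0$, and let $h\ge0$ be bounded and supported in $\D$. Then
\[
\int_{\D}|\mathcal Bh|\le\kappa\int_\D h\log_+\frac hI+\frac{\alpha\kappa}{\kappa-1}\,I .
\]
\end{lemma}

\begin{proof}
Put $d(t)=|\{h>t\}|$. Since $h=\int_0^\infty\chi_{\{h>t\}}\,dt$, inequality \eqref{astala} gives
\[
\int_\D|\mathcal Bh|\le\int_0^\infty d(t)\log\frac\alpha{d(t)}\,dt .
\]
For every $y>0$ we have $d\log(\alpha/d)\le d\log(\alpha/y)+y$. Choose $y=\alpha\min\{1,(I/t)^\kappa\}$ and integrate in $t$, noting that $\int_0^\infty d(t)\log_+(t/I)\,dt\le\int h\log_+(h/I)$.
\end{proof}

The following inequality takes the place of the Pohozaev identity.

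\begin{proposition}\label{hopf}
Let $v_k\in W^{2,4}(\Omega)\cap H^1_0(\Omega)$ with $E_k:=\int_\Omega|\nabla v_k|^2>0$. Suppose that
\begin{equation}\label{stress}
-\Delta v_k\,\nabla v_k=\nabla g_k+e_k\quad\text{a.e. in }\Omega,
\end{equation}
where $g_k\ge0$ is Lipschitz and $e_k$ is a bounded vector field. Let $I_k>0$ satisfy
\[
\int_\Omega g_k\le I_k,\qquad I_k+\int_\Omega|e_k|=o(E_k).
\]
Assume either that $\Omega$ is simply connected, or that $\int_{B}|\nabla v_k|^2=o(E_k)$ for some disc $B\subset\Omega$. Then, along a subsequence, for every $\kappa>1$,
\begin{equation}\label{key}
(1-o(1))E_k\le2\kappa\int_\Omega g_k\log_+\frac{g_k}{I_k}.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1. The Hopf differential on the double.}

Let $\Sigma$ be the Schottky double of $\Omega$. It is a closed connected Riemann surface, and it is the sphere if $\Omega$ is simply connected. At points of $\partial\Omega$, its charts come from conformal maps of half-discs, extended by reflection. These maps are smooth up to the boundary, with nonvanishing derivative, by the Kellogg--Warschawski theorem. So in every chart $z=x+iy$ the doubled Euclidean metric is $\rho|dz|^2$, with $\rho$ positive and Lipschitz.

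Extend $v_k$ to $\Sigma$ as an odd function, $g_k$ as an even function, and $e_k$ by reflection. Then $v_k\in W^{2,4}(\Sigma)$, $g_k$ is Lipschitz, and \eqref{stress} holds a.e. on $\Sigma$.

In a chart put $Q_k=(\partial v_k)^2$. Then $Q_k\,dz^2$ is a quadratic differential on $\Sigma$. Since $4|\partial v_k|^2=|\nabla v_k|^2$, its total mass is
\begin{equation}\label{mass}
\int_\Sigma|Q_k|\,dx\,dy=\frac{E_k}2 .
\end{equation}
We have $\db Q_k=\frac12\,\partial v_k\,(\partial_x^2+\partial_y^2)v_k$. Hence \eqref{stress} gives, in each chart of a fixed finite atlas,
\begin{equation}\label{dbar}
\db Q_k=-\tfrac12\,\partial(\rho g_k)+b_k,\qquad|b_k|\le C(g_k+|e_k|).
\end{equation}

\smallskip
\emph{Step 2. $Q_k/E_k$ tends weakly to zero.}

By \eqref{mass}, a subsequence of $Q_k/E_k$ converges in the sense of measures. The functions $\rho g_k$ and $b_k$ are $o(E_k)$ in $L^1$. So by \eqref{dbar} and Weyl's lemma the limit is a holomorphic quadratic differential on $\Sigma$. On the sphere the only such differential is zero. Under the other assumption the limit vanishes on $B$, and hence on $\Sigma$.

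\smallskip
\emph{Step 3. Conclusion.}

Take a finite smooth partition of unity on $\Sigma$, each member $\zeta$ having compact support in a coordinate disc $\D$. Applying $\mathcal C$ to $\db(\zeta Q_k)$ and using \eqref{dbar}, we get
\[
\zeta Q_k=-\tfrac12\,\mathcal B(\zeta\rho g_k)+\mathcal C\big(Q_k\db\zeta+\zeta b_k+\tfrac12\rho g_k\,\partial\zeta\big).
\]
After division by $E_k$, the argument of $\mathcal C$ is bounded in $L^1$ and tends to zero in the sense of measures. The kernel $1/z$ is the sum of a continuous function and a function with arbitrarily small $L^1$ norm. It follows that the last term is $o(E_k)$ in $L^1(\D)$.

We now apply Lemma \ref{LlogL} with $I=I_k$. Since $\log_+(\zeta\rho g_k/I_k)\le\log_+(g_k/I_k)+C$ and $\int g_k\le I_k=o(E_k)$, we obtain
\[
\int\zeta|Q_k|\,dx\,dy\le\frac\kappa2\int\zeta\,g_k\log_+\frac{g_k}{I_k}\;\rho\,dx\,dy+o(E_k).
\]
Sum over the partition of unity. The left-hand sides add up to $E_k/2$, by \eqref{mass}. The integrals on the right add up to $2\int_\Omega g_k\log_+(g_k/I_k)$. This proves \eqref{key}.
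\end{proof}

We now consider solutions $(\lambda_k,u_k)$ of \eqref{P} with $\lambda_k\le\Lambda$, under one of the following assumptions:
\begin{itemize}
\item[(A)] $\Omega$ is simply connected;
\item[(B)] $\lambda_kf(u_k)$ is bounded in $L^\infty_{loc}(\Omega\setminus\mathcal S)$ for some finite set $\mathcal S$.
\end{itemize}
The next result is the rigorous form of the statement that every layer needs another layer below it.

\begin{proposition}\label{gap}
Assume \eqref{H1}, and {\rm(A)} or {\rm(B)}. Suppose that there are levels $T_k\to\infty$ with
\begin{equation}\label{low}
\big\|\lambda_kf(u_k)\chi_{\{|u_k|\le T_k\}}\big\|_{L^4(\Omega)}\le C .
\end{equation}
Then $\|u_k\|_\infty\le T_k$ for all large $k$.
\end{proposition}

\begin{proof}
Suppose that the open set $A_k=\{|u_k|>T_k\}$ is nonempty along a subsequence. We may assume $T_k\ge t_0$.

\smallskip
\emph{Step 1. Splitting the solution.}

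Put $\mu_k=\lambda_kf(u_k)\chi_{A_k}$. Let $v_k\in H^1_0(\Omega)$ solve $-\Delta v_k=\mu_k$, and let $w_k=u_k-v_k$. By \eqref{low}, $w_k$ is bounded in $C^1(\overline\Omega)$. Define
\[
g_k=\lambda_k\big(F(u_k)-F(\pm T_k)\big)\ \text{ on }\{\pm u_k>T_k\},\qquad g_k=0\ \text{ outside }A_k .
\]
Then $g_k$ is Lipschitz, $0<g_k\le\lambda_kF(u_k)$ on $A_k$, and $\nabla g_k=\mu_k\nabla u_k$ a.e. So \eqref{stress} holds with $e_k=-\mu_k\nabla w_k$. Set
\[
I_k=\int_\Omega g_k>0,\qquad J_k=\int_\Omega u_k\mu_k,\qquad E_k=\int_\Omega|\nabla v_k|^2 .
\]
By \eqref{super}, $u_k\mu_k=|u_k||\mu_k|$, and
\begin{equation}\label{basic}
\int_\Omega|\mu_k|\le\frac{J_k}{T_k},\qquad\int_{A_k}g_k\log F(u_k)\le\frac{J_k}\theta .
\end{equation}
Since $E_k=J_k-\int w_k\mu_k$, and $\log F(u_k)\to\infty$ uniformly on $A_k$, it follows that
\begin{equation}\label{small}
E_k=(1+o(1))J_k,\qquad I_k+\int_\Omega|e_k|=o(E_k).
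\end{equation}

\smallskip
\emph{Step 2. Proposition \ref{hopf} applies.}

Under (A) this is clear. Under (B), for every compact $K\subset\Omega\setminus\mathcal S$,
\[
\int_K\mu_k^2\le C_K\int_\Omega|\mu_k|=o(E_k).
\]
So every weak limit of $v_k/\sqrt{E_k}$ in $H^1_0(\Omega)$ is harmonic in $\Omega\setminus\mathcal S$. Finite sets have zero capacity, so this limit is harmonic in $\Omega$ and hence zero. By Rellich's theorem $v_k/\sqrt{E_k}\to0$ in $L^2(\Omega)$. Interior estimates then give $\int_B|\nabla v_k|^2=o(E_k)$ for any disc $B$ with $\overline B\subset\Omega\setminus\mathcal S$.

\smallskip
\emph{Step 3. The energy of the upper part tends to zero.}

Fix $\kappa>1$ with $2\kappa<\theta$. On $A_k$ we have $\log_+(g_k/I_k)\le\log F(u_k)+\log_+(\Lambda/I_k)$. By \eqref{key}, \eqref{basic} and \eqref{small},
\[
\Big(1-\frac{2\kappa}\theta-o(1)\Big)E_k\le2\kappa\,I_k\log_+\frac\Lambda{I_k}.
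\]
Since $I_k=o(E_k)$, this forces $I_k\to0$, and
\begin{equation}\label{EI}
E_k\le CI_k\log(1/I_k).
\end{equation}

\smallskip
\emph{Step 4. Contradiction.}

For large $k$ we have $|v_k|\ge T_k/2$ on $A_k$. Moser's inequality \cite{Mos} states that $\int_\Omega\exp(4\pi v_k^2/E_k)\le C$. Hence $|A_k|\le C\exp(-\pi T_k^2/E_k)$. By Jensen's inequality,
\[
\int_{A_k}g_k\log g_k\ge I_k\log\frac{I_k}{|A_k|}\ge I_k\Big(\frac{\pi T_k^2}{E_k}-\log\frac1{I_k}-C\Big).
\]
On the other hand, by \eqref{basic}, \eqref{small} and \eqref{EI},
\[
\int_{A_k}g_k\log g_k\le\frac{J_k}\theta+I_k\log\Lambda\le CI_k\log\frac1{I_k}.
\]
Comparing the two bounds and using \eqref{EI} once more, we find
\[
T_k^2\le CE_k\log(1/I_k)\le CI_k\log^2(1/I_k)\to0 .
\]
This contradicts $T_k\to\infty$.
\end{proof}

\begin{corollary}\label{nobubble}
Assume \eqref{H1}, and {\rm(A)} or {\rm(B)}. If $\lambda_k\to0$, or if $u_k$ converges a.e. to a bounded function, then $(u_k)$ is bounded in $L^\infty(\Omega)$.
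\end{corollary}

\begin{proof}
In both cases there is a constant $C_0$ such that, for every fixed $T$,
\[
\limsup_{k\to\infty}\big\|\lambda_kf(u_k)\chi_{\{|u_k|\le T\}}\big\|_{L^4}\le C_0 .
\]
In the first case $C_0=0$. In the second, if $u$ is the limit, dominated convergence gives $C_0=\Lambda\|f(u)\|_{L^4}$. A diagonal argument provides levels $T_k\to\infty$ satisfying \eqref{low}. By Proposition \ref{gap}, $|u_k|\le T_k$ in $\Omega$ for large $k$. Then \eqref{low} says that $\Delta u_k$ is bounded in $L^4(\Omega)$, and the claim follows.
\end{proof}

\section{Proof of Theorems \ref{morse} and \ref{poho}}\label{S4}

\begin{proof}[Proof of Theorem \ref{morse}]
Suppose that a sequence of solutions satisfies \eqref{ind} and $\|u_k\|_\infty\to\infty$. Pass to a subsequence for which Proposition \ref{exh} holds and $\lambda_k\to\lambda_\infty\ge0$. By \eqref{locbd}, assumption (B) is satisfied. If $\lambda_\infty>0$, Proposition \ref{limit} shows that a further subsequence converges a.e. to a bounded function. So, whether $\lambda_\infty$ is zero or positive, Corollary \ref{nobubble} gives a contradiction.
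\end{proof}

\begin{proof}[Proof of Theorem \ref{poho}]
i) By Corollary \ref{nobubble} there are $\lambda_0$ and $C_1$ such that all solutions with $\lambda<\lambda_0$ satisfy $\|u\|_\infty\le C_1$. For two such solutions $u,\tilde u$ with the same $\lambda$,
\[
\lambda_1\int_\Omega(u-\tilde u)^2\le\lambda\max_{|t|\le C_1}|f'(t)|\int_\Omega(u-\tilde u)^2 .
\]
After decreasing $\lambda_0$ we get $u=\tilde u$. Existence for small $\lambda$ follows from the implicit function theorem.

\smallskip
ii) Suppose that $\lambda_k\le\Lambda$ and
\[
E_k=\int_\Omega|\nabla u_k|^2=\lambda_k\int_\Omega u_kf(u_k)\to\infty .
\]
Put $G=F-\min_\R F\ge0$ and fix $2<2\kappa<\theta'<\theta$. By \eqref{super}, for all $t\in\R$ and $\varepsilon>0$,
\[
G(t)\le\varepsilon\,tf(t)+C_\varepsilon,\qquad G(t)\log_+(\Lambda G(t))\le\frac{tf(t)}{\theta'}+C .
\]
Take $v_k=u_k$, $g_k=\lambda_kG(u_k)$, $e_k=0$ and $I_k=1+\int g_k$. The first inequality gives $I_k=o(E_k)$, so Proposition \ref{hopf} applies. With the second inequality it yields
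\[
(1-o(1))E_k\le\frac{2\kappa}{\theta'}E_k+C,
\]
which is impossible.

\smallskip
iii) By ii), along a subsequence $\lambda_k\to\lambda_\infty$, and $u_k\to u_\infty$ weakly in $H^1_0(\Omega)$ and a.e. Corollary \ref{nobubble} shows that $\lambda_\infty>0$ and that $u_\infty$ is unbounded. Since $tf(t)$ is bounded below, ii) also bounds $\int_\Omega|u_kf(u_k)|$. Hence $f(u_k)$ is equi-integrable and converges to $f(u_\infty)$ in $L^1(\Omega)$. We can therefore pass to the limit in the equation.
\end{proof}

\section{Further results and open questions}\label{S5}

Our theorems give information on the global branch of the Gelfand problem. A solution is called degenerate if the linearized Dirichlet problem has a nontrivial kernel.

\begin{corollary}\label{gelfand}
Let $f\in C^1([0,\infty))$ be positive and satisfy the limit conditions in \eqref{H1} and \eqref{H2} as $t\to+\infty$. Let $\Omega$ be any smooth bounded planar domain, and let $\mathcal K\subset[0,\infty)\times C(\overline\Omega)$ be the connected component of the set of nonnegative solutions that contains $(0,0)$. Then:
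\begin{itemize}
\item[i)] $\|u\|_\infty$ is unbounded on $\mathcal K$, and $m(u)\to\infty$ as $\|u\|_\infty\to\infty$;
\item[ii)] $\mathcal K$ contains degenerate solutions with arbitrarily large $L^\infty$ norm;
\item[iii)] if $\Omega$ is simply connected, then for some $\lambda>0$ problem \eqref{P} has a nonnegative unbounded weak solution in $H^1_0(\Omega)$.
\end{itemize}
\end{corollary}

\begin{proof}
Extend $f$ to $\R$ so that \eqref{H1} and \eqref{H2} hold. By Rabinowitz's continuation theorem \cite{Rab}, applied to $u=\lambda(-\Delta)^{-1}f(u^+)$, the set $\mathcal K$ is unbounded. Since $f(t)\ge ct$ for $t\ge0$, testing with the first eigenfunction gives $\lambda\le\lambda_1/c$ on $\mathcal K$. Now i) follows from Theorem \ref{morse}, and iii) from Theorem \ref{poho}.

To prove ii), suppose that all solutions in $\mathcal K$ with $\|u\|_\infty\ge R$ are nondegenerate, for some $R>0$. Closed bounded subsets of $\mathcal K$ are compact. In particular the Morse index is at most some $M$ on $\mathcal K\cap\{\|u\|_\infty=R\}$.

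For any $R'>R$, the compact set $\mathcal K\cap\{R\le\|u\|_\infty\le R'\}$ has a component meeting both $\{\|u\|_\infty=R\}$ and $\{\|u\|_\infty=R'\}$. Otherwise it would split into two disjoint compact sets separating these two levels, and $\mathcal K$ would be disconnected. By nondegeneracy the Morse index is constant on this component, hence at most $M$. As $R'$ is arbitrary, this contradicts i).
\end{proof}

Our proofs do not identify the individual layers of a blowing-up solution, so the analogue of Theorem \ref{radial} iii) is not established here. We end with three questions.

\smallskip
\textbf{(Q1)} In a simply connected domain, is the singular set of the limit $u_\infty$ in Theorem \ref{poho} finite? If so, does $u_k$ form an infinite tower of singular Liouville bubbles at each of its points?

\smallskip
\textbf{(Q2)} Does uniqueness for small $\lambda$ characterize simply connected domains? By Theorem \ref{morse}, under \eqref{H2} any large solutions with $\lambda\to0$ must have diverging Morse index.

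\smallskip
\textbf{(Q3)} Does Theorem \ref{morse} hold under \eqref{H1} alone? Assumption \eqref{H2} was used only in Section \ref{S2}.

\end{document}
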